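\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Lower bounds for halfspace range searching in the group model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In halfspace range searching we preprocess $n$ weighted points of $\R^d$ into $s$ memory cells, so that the total weight in any halfspace can be computed from $t$ cells. Polynomial lower bounds have long been known when subtraction is forbidden. When it is allowed (the group model), proving a superlogarithmic bound on $t$ has been open, even for linear space.

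We show that if answers are integer combinations of cells with bounded coefficients, then $t=\Omega(n^{(1-1/d)n/s}/\log n)$, whatever the preprocessing. So linear space forces polynomial query time, already for halfplanes. For $s=n$ the bound is optimal up to the logarithm. At the other end of the trade-off we allow arbitrary real coefficients and show that constant query time forces $s\geq n^{d-o(1)}$. This matches the size of the table of all answers.

Our techniques resemble the project-and-glue method that Sinha developed for reconstructing depth-3 circuits. The first bound projects the memory to a torus and glues the answers along hyperplanes that carry a single point. The second peels off the cells of a query by projections, and bounds the remainder by the rescaling and trace method behind Quantitative Sylvester--Gallai theorems.
\end{abstract}

\tableofcontents

\section{Introduction}

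Range searching is one of the basic problems of computational geometry. For halfspaces in $\R^d$, space $s$ between $n$ and $n^d$ allows query time about $n/s^{1/d}$ \cite{Mat93}. The unconditional evidence that this is optimal comes mainly from models in which stored sums can only be added. There every stored set used by a query must lie inside the query range, and the proofs depend on this. Once we may subtract, stored sums can cancel one another and no such constraint remains. Extending the lower bounds to this setting is a long-standing problem \cite{AE99,GPRW20}.

For a finite set $P\subset\R^d$, weights $w=(w_p)_{p\in P}$ and a closed halfspace $H$, write $w(H)=\sum_{p\in P\cap H}w_p$.

\begin{mdframed}
\begin{definition}[Scheme]
Let $G$ be an abelian group. A \emph{scheme} for $P$ over $G$ with \emph{space} $s$ consists of an arbitrary map $\Phi:G^P\to G^s$ and vectors $c_H\in\Z^s$, depending only on $P\cap H$, such that
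\[
w(H)=\sum_{j=1}^s c_{H,j}\,\Phi(w)_j\qquad\text{for all $w\in G^P$ and all halfspaces $H$.}
\]
The \emph{query time} $t$ is the largest number of nonzero entries of a vector $c_H$. We put $\Delta=\max_{H,j}|c_{H,j}|$. A \emph{real scheme} is defined in the same way with $G=\R$ and $c_H\in\R^s$.
\end{definition}
\end{mdframed}

Input weights that are read directly count among the $s$ cells. A scheme that adds and subtracts distinct cells has $\Delta=1$. Our main theorem is the following.

\begin{theorem}[Small space]\label{main}
For every $d\geq2$ there is $\kappa_d>0$ with the following property. For every $n\geq 2$ there is a set $P$ of $n$ points in $\R^d$ such that every scheme for $P$ over $\Z$, over $\R$, or over $\Z_N$ with $N\geq n$, satisfies
\[
t\Delta^2\ \geq\ \max_H\sum_j c_{H,j}^2\ \geq\ \kappa_d\,\frac{n^{(1-1/d)\,n/s}}{\ln n}.
\]
\end{theorem}

For bounded $\Delta$ this has three consequences.
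\begin{itemize}
\item Space $O(n)$ forces $t\geq n^{\Omega(1)}$.
\item Space $(1+o(1))n$ forces $t\geq n^{1-1/d-o(1)}$.
\item Polylogarithmic query time forces $s=\Omega(n\log n/\log\log n)$.
\end{itemize}
The exponent $1-1/d$ is optimal. Every $n$-point set has a spanning path that each hyperplane crosses $O(n^{1-1/d})$ times \cite{CW89}, and prefix sums along this path give $s=n$, $\Delta=1$ and $t=O(n^{1-1/d})$.

Our second theorem treats the opposite end of the trade-off and makes no assumption on the coefficients.

\begin{theorem}[Constant query time]\label{second}
Fix $d\geq2$ and $t\geq1$. For all large $n$ there is a set $P$ of $n$ points in $\R^d$ such that every scheme over $\Z$, and every real scheme, with query time at most $t$ has
\[
s\ \geq\ n^d\exp\!\big(-O_{d,t}\big((\ln n)^{1-1/(16t^3)}\big)\big)=n^{d-o(1)}.
\]
\end{theorem}

Storing every answer gives $s=O(n^d)$ and $t=1$, so this exponent is optimal too. Both theorems also hold for simplex queries and ball queries, since every set $P\cap H$ is cut out by a simplex and by a ball.

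We do not obtain the whole conjectured trade-off. The exponent in Theorem \ref{main} decays as $s/n$ grows. That theorem also charges for large coefficients, such as those a query algorithm could build by repeated doubling.

\subsection{Previous Work and Connections}

The closest earlier lower bounds are these.
\begin{itemize}
\item Without subtraction, polynomial bounds were proved for simplices by Chazelle \cite{Cha89} and for halfspaces by Br\"onnimann, Chazelle and Pach \cite{BCP93}.
\item With subtraction, Chazelle \cite{Cha98} showed by a spectral argument that $n$ offline halfplane queries need $\Omega(n\log n)$ operations. P\u{a}tra\c{s}cu \cite{Pat07} proved a static bound of $\Omega(\log n/\log\log n)$ for orthogonal ranges.
\item Larsen \cite{Lar14} used discrepancy to prove polynomial bounds on the product of update time and query time, with bounded coefficients in both the stored sums and the queries. These bounds do not restrict static structures.
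\item Golovnev, Posobin, Regev and Weinstein \cite{GPRW20} proved the first polynomial static bound in the group model. Like Theorem \ref{main}, it concerns linear space and small integer query coefficients. Their ranges are specially built polygons whose number of sides grows with $n$. The use of Diophantine pigeonhole arguments in this model is due to them.
\item For unrestricted coefficients, cell sampling gives $t=\Omega(\log(m/n)/\log(s/n))$ for suitable problems with $m$ queries; see \cite{DGW19}. When $m$ is polynomial in $n$, this is a space bound of only $n^{1+O(1/t)}$. Dvir, Golovnev and Weinstein \cite{DGW19} showed that an explicit bound $t=\omega(\log^2n)$ for linear space and unrestricted coefficients would give new rigid matrices.
\end{itemize}
To our knowledge, Theorem \ref{main} is the first superlogarithmic static bound in the group model for ranges of constant description complexity. Likewise, we know of no earlier space bound $n^{1+\Omega(1)}$ for such ranges that holds, with one exponent, for every constant query time.

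\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$ and $\T=\R/\Z$. The Euclidean norm of a vector is $|\cdot|$ and the operator norm is $\|\cdot\|$. Two operators are \emph{within $\eta$} if their difference has norm at most $\eta$. A \emph{contraction} has norm at most $1$. Finally, $a_+=\max(a,0)$.

\subsection{Summary of Technical Ideas}

Sinha \cite{Sin16} studies a sum of two products of linear forms by passing to quotients in which one product vanishes. Each quotient determines the other product only ambiguously. He removes the ambiguity by gluing along lines that carry exactly one unknown point. Such lines are supplied by the Quantitative Sylvester--Gallai theorem \cite{BDWY11,DSW14}, which is proved by rescaling a sparse matrix until its Gram matrix is dominated by the diagonal. Our proofs resemble this plan of \cite{Sin16}, although we use none of its lemmas.

\subsubsection{Projecting to a Torus and Gluing}

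For Theorem \ref{main} the quotient is $\R\to\T$.
\begin{itemize}
\item {\bf Project.} Many weight vectors have almost the same memory contents modulo $1$. For their differences, every halfspace sum is close to an unknown integer.
\item {\bf Glue.} Sweep a hyperplane that meets one point at a time. The unknown integer cannot change at any step, so it is always $0$.
\item {\bf Count.} The differences therefore have small halfspace sums over $\R$. A diagonally dominant Gram matrix shows that there are few such vectors.
\end{itemize}

\subsubsection{Peeling by Orthogonal Projections}

With real coefficients there is no torus to project to. We instead look at the sparse matrix whose rows are the queries and whose columns are the cells. We project away the columns used by some of the probes, in an order that kills one kind of term at a time. After a rescaling of the rows, what survives has low rank. The pieces glue to a local description of the projection onto the whole column space, and nearly orthogonal queries are incompatible with such a description.

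Several other ideas enter. Combining rescaling with clustering comes from Dvir, Saraf and Wigderson \cite{DSW17}, and a related question about spans of two vectors is studied in \cite{BDHS14}. The link between small non-expanding sets and large eigenvalues is that of \cite{ABS10}; we use it through Nash's iteration. Lowering the weights of rows of high leverage is modelled on \cite{CLM15}. Indexing operators by sets of probes imitates the cluster expansions of $N$-body spectral theory.

\section{An Illustrative Example}

Let $P$ be the $\sqrt n\times\sqrt n$ grid, and let $G=\Z$ and $\Delta=1$. A halfplane meets each row in a prefix or a suffix. So the prefix sums of the rows form a scheme with $s=n$ and $t\leq2\sqrt n$.

Now take any scheme, and consider the $n^n$ weight vectors in $\{0,\ldots,n-1\}^P$. Cut $\T$ into $5t$ equal arcs. For each cell $j$, record the arc containing $\Phi(w)_j/n$. Some record is shared by at least $n^n(5t)^{-s}$ vectors. If $w$ and $w'$ share it, every halfplane sum of $(w-w')/n$ is within $1/5$ of an integer.

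Lemmas \ref{glue} and \ref{count} below show that, modulo $1$, there are at most $n^n(C/\sqrt n)^{n/2}$ such differences, for a constant $C$. Hence
\[
5t\geq(\sqrt n/C)^{n/(2s)}.
\]
This is already polynomial when $s=O(n)$. In the next section we replace the product of arcs by a larger convex set, which doubles the exponent.

\section{Lower bound for small space}

Let $L=\lceil n^{1/d}\rceil$ and let $P$ be any $n$ points of $[L]^d$. Fix a scheme and put $\tau=\max_H|c_H|^2$, so that $1\leq\tau\leq t\Delta^2$. If $G$ is $\Z$ or $\R$, set $N=n$. In all three cases $\chi(g)=g/N\bmod 1$ is a homomorphism $G\to\T$.

Let $M$ be the number of distinct sets $P\cap H$. Halfspaces have VC dimension $d+1$, so $M\leq(n+1)^{d+1}$.

We also have $s\geq n$. Indeed, every single weight is a difference of two halfspace sums. Over $\Z_N$ this makes $\Phi$ injective. Over $\Z$ or $\R$ it shows that the halfspace incidence matrix has rank $n$, and its columns lie in the column space of $(c_{H,j})$.

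\subsection{Projection to the Torus}

\begin{lemma}\label{project}
Let $\eta=(200\,\tau\ln(4M))^{-1/2}$. There are at least $N^n\eta^s$ vectors $\theta\in N^{-1}\Z^P\cap(-\frac12,\frac12]^P$ such that $\theta(H)$ is within $1/5$ of an integer for every $H$.
\end{lemma}

\begin{proof}
Define
\[
Q=\{z\in[-\eta,\eta]^s:\ |\ip{c_H}{z}|\leq 1/10\text{ for all }H\}.
\]
For $z$ uniform in the cube, Hoeffding's inequality gives
\[
\Pr\big[|\ip{c_H}{z}|>1/10\big]\leq2\exp\big(-1/(200\eta^2\tau)\big)=1/(2M).
\]
So $Q$ has volume at least $\frac12(2\eta)^s\geq\eta^s$. As $\eta<1/2$, it maps injectively into $\T^s$.

To each $w\in\{0,\ldots,N-1\}^P$ attach the point $\chi(\Phi(w))\in\T^s$. A uniformly random translate of $Q$ contains a given point with probability at least $\eta^s$. So some translate contains the points attached to a set $W$ of at least $N^n\eta^s$ vectors.

Fix $w_0\in W$. For $w\in W$ let $\theta^w\in(-\frac12,\frac12]^P$ be congruent to $(w-w_0)/N$ modulo $1$. These vectors are distinct. There are $z,z_0\in Q$ with $\chi(\Phi(w))-\chi(\Phi(w_0))\equiv z-z_0$. Since $c_H$ is integral,
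\[
\theta^w(H)\equiv\ip{c_H}{z}-\ip{c_H}{z_0}\pmod 1 .
\]
The right side has absolute value at most $1/5$.
\end{proof}

\subsection{Gluing the Projections}

\begin{lemma}\label{glue}
Let $\theta\in[-\frac12,\frac12]^P$. If every $\theta(H)$ is within $1/5$ of an integer, then $|\theta(H)|\leq1/5$ for every $H$.
\end{lemma}

\begin{proof}
Fix $H$. After a small shift and then a small rotation, which do not change $P\cap H$, every hyperplane parallel to the boundary of $H$ contains at most one point of $P$. Translating $H$ gives halfspaces $H_0,H_1,\ldots,H_k=H$, where $H_0$ misses $P$ and each $H_{i+1}$ contains exactly one more point than $H_i$.

We have $\theta(H_0)=0$. If $|\theta(H_i)|\leq\frac15$, then $|\theta(H_{i+1})|\leq\frac15+\frac12<\frac45$. The only integer that can be within $\frac15$ of $\theta(H_{i+1})$ is therefore $0$. The lemma follows by induction.
\end{proof}

\subsection{Counting the Lifted Vectors}

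The next inequality is a form of Alexander's discrepancy bound \cite{Ale90}.

\begin{lemma}\label{disc}
There is a constant $C_d$ such that every $\theta\in\R^P$ with $|\theta(H)|\leq1$ for all $H$ satisfies $|\theta|^2\leq C_dL$.
\end{lemma}

\begin{proof}
See Appendix \ref{appdisc}.
\end{proof}

\begin{lemma}\label{count}
There is a constant $C_d'\geq1$ such that at most $N^n(C_d'\,n^{1/d-1})^{n/2}$ vectors $\theta\in N^{-1}\Z^P$ satisfy $|\theta(H)|\leq1$ for all $H$.
\end{lemma}

\begin{proof}
Centre a cube of side $1/N$ at each such vector. The cubes have disjoint interiors. By Lemma \ref{disc} and $N\geq n$, they lie in the ball of radius $R=\sqrt{C_dL}+1$ about the origin. This ball has volume at most $(2\pi eR^2/n)^{n/2}$, and $R^2=O_d(n^{1/d})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{glue}, the vectors of Lemma \ref{project} are among those counted in Lemma \ref{count}. Thus $\eta^s\leq(C_d'n^{1/d-1})^{n/2}$. Since $n/s\leq1$,
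\[
200\,\tau\ln(4M)=\eta^{-2}\geq n^{(1-1/d)n/s}/C_d'.
\]
Finally, $\ln(4M)=O_d(\ln n)$.
\end{proof}

\section{Lower bound for arbitrary coefficients}\label{arb}

Theorem \ref{second} follows from an incidence theorem about subspaces spanned by a few members of a fixed set of vectors.

\begin{theorem}\label{incidence}
For every $q\geq2$ there is a constant $A_q>0$ with the following property. Let $m\geq16$ and put
\[
\Lambda(m)=\exp\big(A_q(\ln m)^{1-1/(2q^3)}\big).
\]
Let $z_1,\ldots,z_m\in\R^n$ be unit vectors with $|\ip{z_x}{z_y}|\leq1/\Lambda(m)$ for $x\neq y$. If each $z_x$ lies in the span of at most $q$ of the vectors $v_1,\ldots,v_s\in\R^n$, then $s\geq m/\Lambda(m)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{second}]
Put $q=2t$, $r=\lceil\Lambda(n^d)\rceil$ and $k=\lfloor n/(dr^d)\rfloor$. We use the Elekes-type grid $P=[r]^{d-1}\times[drk]$. It has at most $n$ points. Any points added to make the number exactly $n$ get weight zero and are ignored.

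Let $v_j\in\R^P$ list the contents of cell $j$ as $w$ runs over the standard basis vectors. Then the indicator vector of $P\cap H$ is $\sum_jc_{H,j}v_j$. The indicator of the points on a hyperplane is a difference of two such vectors. So it lies in the span of $q$ of the $v_j$.

Consider the $m=k^d$ hyperplanes
\[
X_d=a_0+a_1X_1+\cdots+a_{d-1}X_{d-1},\qquad a\in[k]^d.
\]
Each contains $r^{d-1}$ points of $P$, and any two share at most $r^{d-2}$. Their normalized indicators have inner products at most $1/r\leq1/\Lambda(m)$. Theorem \ref{incidence} gives $s\geq k^d/\Lambda(n^d)$, which is the stated bound.
\end{proof}

The rest of this section proves Theorem \ref{incidence}. We call the elements of $[m]$ \emph{rows}. Padding with zero coefficients, write
\[
z_x=\sum_{j=1}^q\alpha_j(x)\,v_{a_j(x)},\qquad a_j:[m]\to[s].
\]
The letters $S,T,U$ always denote nonempty subsets of $[q]$.

\begin{mdframed}
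We fix the following parameters.
\begin{enumerate}
\item $\gamma=1/(2q^3)$ and $\beta=(\ln m)^{-\gamma}$.
\item $\Gamma=8\cdot4^q(1+\log_2m)$ and $K_0=e\,(20\Gamma)^{2/\beta}$.
\item $\rho=\lceil(4/\beta)\ln\ln m\rceil$ and $b=(13\rho)^{q^2}$.
\end{enumerate}
\end{mdframed}

\subsection{Clusters and Flat Operators}

We first discard rows so that walks along shared cells mix quickly.

\begin{lemma}\label{regular}
There are a set $\Omega\subseteq[m]$ with $|\Omega|\geq\frac12m^{1-2^q\beta}$ and, for each $S$, a number $B_S$ and a partition of $\Omega$ into \emph{$S$-clusters} of size at most $B_S$, such that:
\begin{enumerate}
\item The $\{j\}$-clusters are the nonempty fibres of $a_j$ on $\Omega$. If $S\subseteq T$, the $S$-clusters refine the $T$-clusters.
\item Every $\{j\}$-cluster has at least $B_{\{j\}}/K_0$ rows.
\item Let $E_S(x,y)$ be $1/B_S$ if $x,y$ lie in one $S$-cluster, and $0$ otherwise. Let $\delta_x$ be the indicator of $x$. Then for all $S,T$ and all $x\in\Omega$,
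\[
|(E_SE_T)^\rho E_S\,\delta_x|^2\leq K_0/B_{S\cup T}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{appregular}.
\end{proof}

We work in $\mathcal H=\bigoplus_{x\in\Omega}\R^{q+1}$. An operator $F$ on $\mathcal H$ has blocks $F(x,y)$ of size $(q+1)\times(q+1)$. It is \emph{supported on} $Y\subseteq\Omega$ if its blocks vanish outside $Y\times Y$.

\begin{definition}[Flat operator]
$F$ is \emph{$(S,K)$-flat} if it is a contraction and $\|F(x,y)\|\leq K\,E_S(x,y)$ for all $x,y$.
\end{definition}

\begin{lemma}\label{flat}
Let $0<\eta<1$ and $K\geq\max(K_0,1/\eta,q+1)$. Let $F$ be $(S,K)$-flat and $F'$ be $(T,K)$-flat, both supported on $Y$.
\begin{enumerate}
\item $F$ has at most $K^5|Y|/B_S$ singular values above $\eta$.
\item $FF'$ is within $\eta$ of an $(S\cup T,K^{13\rho})$-flat operator supported on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{appflat}.
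\end{proof}

\subsection{Peeling by Projections}

Fix $\varepsilon>0$ so small that
\begin{equation}\label{eps}
\varepsilon^2\sum_{x\in\Omega}\sum_{j=1}^q|v_{a_j(x)}|^2\leq1/10 .
\end{equation}
Let $e_0,\ldots,e_q$ be the standard basis of $\R^{q+1}$ and put $\xi_j(x)=\alpha_j(x)e_0+\varepsilon e_j$. For each $x$, the vectors $\xi_1(x),\ldots,\xi_q(x)$ are linearly independent.

A \emph{scaling} is a vector $u\in[0,\infty)^\Omega$. For $j\in[q]$ and a $\{j\}$-cluster $X$, the \emph{column} $\varphi_{j,X}\in\mathcal H$ has entry $\exp(-u_x)\xi_j(x)$ at each $x\in X$ and is zero elsewhere.

Given $u$ and $Y\subseteq\Omega$, let $V_S$ be the span of the columns $\varphi_{j,X}$ with $j\in S$ and $X\subseteq Y$. Let $P_S=P_S(Y,u)$ be the orthogonal projection onto $V_S$. We call this the \emph{system} $(Y,u)$. The main case is $Y=\Omega$; other sets $Y$ arise in the proof of Lemma \ref{scaling}.

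Order the nonempty subsets of $[q]$ so that $S$ precedes $T$ whenever $S\subsetneq T$. Define
\[
\Pi_T=\prod_{S\subsetneq T}(I-P_S),\qquad D_T=\Pi_TP_T,
\]
where earlier factors act first, and $\Pi_T=I$ if $|T|=1$. Each factor of $\Pi_T$ maps $V_T$ into itself and fixes $V_T^\perp$ pointwise. Hence $D_T$ is a contraction supported on $Y$, its range lies in $V_T$, and
\begin{equation}\label{expand}
P_T=I-\Pi_T+D_T .
\end{equation}
Every column spanning $V_T$ lives on a single $T$-cluster, so $D_T$ is block diagonal with respect to the $T$-clusters.

A \emph{word} is a nonempty product $D_{S_1}\cdots D_{S_k}$. Its \emph{letters} are $S_1,\ldots,S_k$ and its \emph{type} is their union. Its range lies in $V_{S_1}$.

\begin{lemma}\label{words}
There is a constant $J=J(q)\geq2^{q^2}$ such that each of the following is a signed sum of at most $J$ words, each of length at most $2^{q^2}$.
\begin{enumerate}
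\item $P_T$, using letters contained in $T$.
\item $\Pi_TP_U$ for $U\subsetneq T$, using words of type exactly $T$ whose letters are proper subsets of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from \eqref{expand} by induction on $|T|$, since $I-\Pi_T$ is a signed sum of nonempty products of operators $P_S$ with $S\subsetneq T$.

For part 2, expand $P_U$ into words and apply the factors of $\Pi_T$ one at a time. We claim that after $I-P_S$ has been applied, every remaining word has a type later than $S$. By induction, each word $W$ present before this step has type $S$ or later. If its type is $S$, its range lies in $V_S$ and $(I-P_S)W=0$. Otherwise expand $W-P_SW$ by part 1. The resulting types contain the type of $W$, so they are later than $S$. This proves the claim. After the last factor, the only possible type is $T$.

Each product above has at most $2^q$ factors $P_S$ with $|S|<|T|$. So the maximal length grows by a factor of at most $2^q$ when $|T|$ increases by one. The number of words is bounded in terms of $q$ alone.
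\end{proof}

\begin{corollary}\label{wordflat}
Let $\eta,K$ be as in Lemma \ref{flat}, and let $W$ be a word of type $T$ and length at most $2^{q^2}$. Suppose that for each letter $S$ of $W$, the operator $D_S$ is within $\eta$ of an $(S,K)$-flat operator supported on $Y$. Then $W$ is within $2J\eta$ of a $(T,K^b)$-flat operator supported on $Y$.
\end{corollary}

\begin{proof}
Replace each factor by its flat approximation. Multiply along a binary tree of depth at most $q^2$, applying Lemma \ref{flat}(2) at each internal node. All operators are contractions, so each of the at most $2J$ nodes adds error at most $\eta$.
\end{proof}

The next lemma plays the role of the Sylvester--Gallai rank bound. It makes no assumption on the conditioning of the columns.

\begin{lemma}\label{rank}
Let $|T|\geq2$, $0<\eta\leq1/(6J^3)$ and $K\geq\max(K_0,1/\eta,q+1)$. Suppose that each $D_S$ with $S\subsetneq T$ is within $\eta$ of an $(S,K)$-flat operator supported on $Y$. Then $D_T$ has at most $J^2K^{5b}|Y|/B_T$ singular values above $6J^4\eta$.
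\end{lemma}

\begin{proof}
Every $h\in V_T$ can be written as $\sum_{U\subsetneq T}h_U$ with $h_U\in V_U$. Choose the decomposition minimizing $(\sum_U|h_U|^2)^{1/2}$, and call this minimum $\nu(h)$. The components $h_U$ depend linearly on $h$.

Let $W$ be a word in the expansion of $\Pi_TP_U$. By Corollary \ref{wordflat} and Lemma \ref{flat}(1), $W$ has norm at most $3J\eta$ on a subspace of codimension at most $K^{5b}|Y|/B_T$. There are at most $J^2$ pairs $(U,W)$. So on a subspace $V'\subseteq V_T$ of codimension at most $J^2K^{5b}|Y|/B_T$ we have $|Wh_U|\leq3J\eta\,\nu(h)$ for all these pairs.

Let $h\in V'$ and write
\[
h=(I-\Pi_T)h+\sum_{U\subsetneq T}\Pi_TP_Uh_U .
\]
The first term telescopes into at most $J$ vectors, each of norm at most $|h|$ and each in some $V_S$ with $S\subsetneq T$. The second term is the sum of the vectors $\pm Wh_U$, which also lie in such spaces. This is another decomposition of $h$, so minimality gives
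\[
\nu(h)\leq J|h|+3J^3\eta\,\nu(h).
\]
Therefore $\nu(h)\leq2J|h|$, and
\[
|D_Th|=|\Pi_Th|\leq3J^3\eta\,\nu(h)\leq6J^4\eta|h|.
\]
Since $D_T$ vanishes on $V_T^\perp$, the min-max principle completes the proof.
\end{proof}

\subsection{Rescaling the Rows}

Lemma \ref{rank} assumes flatness but concludes only low rank. We now choose a scaling that turns low rank back into flatness, for all $T$ at once. For $i\in[q]$ put
\[
\eta_i=(20J^4)^{i-q-1},\qquad k_i=(12b)^i,\qquad\text{and let}\quad K_1=\max\big(K_0,(20J^4)^q\big).
\]
Let $D_T=\sum_l\sigma_lf_l(f_l')^*$ be a singular value decomposition. Define
\[
F_T=\sum_l(\sigma_l-\eta_{|T|})_+\,f_l(f_l')^*,\qquad
\ell_T(x)=B_T\sum_l(\sigma_l-\eta_{|T|})_+\big(|f_l(x)|^2+|f_l'(x)|^2\big).
\]
The \emph{load} of row $x$ is $\lambda(x)=\max_T\ell_T(x)^{1/k_{|T|}}$. We need three observations.
\begin{itemize}
\item $\ell_T(x)/B_T$ is the trace of the $(x,x)$ block of $\psi(D_TD_T^*)+\psi(D_T^*D_T)$, where $\psi(a)=(\sqrt a-\eta_{|T|})_+$. So the load is a uniformly continuous function of the contractions $D_T$. It is also continuous in $u$, because the columns are linearly independent.
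\item $F_T$ is a contraction within $\eta_{|T|}$ of $D_T$. It equals $D_T$ times a function of $D_T^*D_T$, so it is supported on $Y$ and block diagonal over the $T$-clusters. By Cauchy--Schwarz, $\|F_T(x,y)\|\leq\sqrt{\ell_T(x)\ell_T(y)}/B_T$. So if $\lambda\leq K$ on $Y$, then $F_T$ is $(T,K^{k_{|T|}})$-flat.
\item $\sum_x\ell_T(x)$ is at most $2B_T$ times the number of singular values of $D_T$ above $\eta_{|T|}$.
\end{itemize}

\begin{lemma}\label{half}
Let $K\geq K_1$, and suppose $\lambda\leq K$ on $Y$ in the system $(Y,u)$. Then at most $|Y|/2$ rows of $Y$ have load at least $K/2$.
\end{lemma}

\begin{proof}
Let $|T|=i$. We claim that $\sum_{x\in Y}\ell_T(x)\leq K^{k_i/2}|Y|$.

If $i=1$, then $D_T=P_T$ has rank at most $K_0|Y|/B_T$ by Lemma \ref{regular}(2). The sum is then at most $2K_0|Y|\leq K^2|Y|$, which suffices. If $i\geq2$, apply Lemma \ref{rank} with $\eta_{i-1}$ and $K^{k_{i-1}}$. Since $6J^4\eta_{i-1}\leq\eta_i$, the sum is at most $2J^2K^{5bk_{i-1}}|Y|\leq K^{6bk_{i-1}}|Y|$. This proves the claim.

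By Markov's inequality, at most $(2/\sqrt K)^{k_i}|Y|\leq2|Y|/\sqrt K$ rows have $\ell_T\geq(K/2)^{k_i}$. There are at most $J$ sets $T$, and $K\geq16J^2$.
\end{proof}

\begin{lemma}\label{scaling}
There is a scaling $u$ that vanishes on at least half of $\Omega$ and for which every load in the system $(\Omega,u)$ is at most $K_1$.
\end{lemma}

\begin{proof}
See Appendix \ref{appscaling}.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem \ref{incidence}]
Take the system $(\Omega,u)$ of Lemma \ref{scaling} and put $K_2=K_1^{bk_q}$. By Lemma \ref{words}(1) and Corollary \ref{wordflat}, $P_{[q]}$ is within $2J^2\eta_q\leq1/10$ of a signed sum of at most $J$ operators, each $(S,K_2)$-flat for some $S$.

For $i\in[n]$ let $g_i\in\mathcal H$ have entries $g_i(x)=\exp(-u_x)z_x(i)e_0$. Then
\[
Z:=\sum_i|g_i|^2=\sum_{x\in\Omega}\exp(-2u_x)\geq|\Omega|/2\geq1/2.
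\]
The combination of columns $\sum_{j,X}v_{a_j(X)}(i)\,\varphi_{j,X}$ has entry
\[
g_i(x)+\varepsilon\exp(-u_x)\sum_jv_{a_j(x)}(i)\,e_j
\]
at row $x$. By \eqref{eps}, the squared distances from the $g_i$ to $V_{[q]}$ sum to at most $1/10$. Hence
\[
\sum_i\ip{P_{[q]}g_i}{g_i}\geq Z-1/10\geq0.8\,Z.
\]

Let $\mu=\max_{x\neq y}|\ip{z_x}{z_y}|$. Each $a_j$ has at most $s$ fibres, so $B_S\geq|\Omega|/s$ for every $S$. An $(S,K_2)$-flat operator $F$ therefore satisfies
\[
\Big|\sum_i\ip{Fg_i}{g_i}\Big|\leq\sum_{x,y}\|F(x,y)\|\,|\ip{z_x}{z_y}|
\leq K_2|\Omega|\Big(\frac1{B_S}+\mu\Big)\leq K_2(s+\mu|\Omega|).
\]
Combining the two estimates gives
\[
0.35\,|\Omega|\leq0.7\,Z\leq JK_2(s+\mu|\Omega|).
\]
If $\mu\leq1/(10JK_2)$, it follows that $s\geq|\Omega|/(4JK_2)\geq m^{1-2^q\beta}/(8JK_2)$.

It remains to estimate the losses. We have $\rho=O((\ln m)^\gamma\ln\ln m)$ and $\ln K_1=O_q(\rho)$. So
\[
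\ln K_2=O_q\big(\rho^{\,q^3+q^2+1}\big)=O_q\big((\ln m)^{1-\gamma}\big),
\]
because $q^3+q^2+2<2q^3$ for $q\geq2$. Also $m^{2^q\beta}=\exp(2^q(\ln m)^{1-\gamma})$. The theorem follows for a large enough $A_q$.
\end{proof}

\section{Conclusion and Future Work}

With bounded query coefficients, halfspace range searching in linear space needs polynomial time even when subtraction is allowed. With any coefficients, constant time needs nearly the full table of answers. Three questions remain.
\begin{itemize}
\item {\bf The middle of the trade-off.} Theorem \ref{main} gives nothing once $s$ reaches $n\log n$. Is $t\geq n^{\Omega(1)}$ when $s=n^{1.01}$?
\item {\bf The exponent for linear space.} Is $t\geq n^{1-1/d-o(1)}$ whenever $s=O(n)$?
\item {\bf Large coefficients.} Can the factor $\Delta^2$ be removed from Theorem \ref{main}? By \cite{DGW19}, doing so for real schemes would have consequences for matrix rigidity.
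\end{itemize}

\appendix

\section{Tools from Discrepancy Theory}\label{appdisc}

We prove Lemma \ref{disc} by Alexander's method \cite{Ale90}, using Schoenberg's representation of distance by Gaussians.

\begin{proof}[Proof of Lemma \ref{disc}]
The total $\sum_p\theta_p$ is a halfspace sum, so its absolute value is at most $1$. Subtract it from one coordinate. This changes $|\theta|$ by at most $1$. We may thus assume $\sum_p\theta_p=0$ and $|\theta(H)|\leq2$ for all $H$. We estimate
\[
\mathcal I=-\sum_{p,p'\in P}\theta_p\theta_{p'}|p-p'|
\]
in two ways.

Let $\omega$ be a uniformly random unit vector. Then $\mathbb E|\ip{\omega}{y}|=\zeta_d|y|$ for a constant $\zeta_d>0$. Let $h_{\omega,a}$ be the indicator of $H_{\omega,a}=\{y:\ip{\omega}{y}\leq a\}$. We have
\[
\zeta_d|p-p'|=\mathbb E\int_\R\big(h_{\omega,a}(p)-h_{\omega,a}(p')\big)^2\,da.
\]
Expanding the square and using $\sum_p\theta_p=0$ gives $\zeta_d\,\mathcal I=2\,\mathbb E\int\theta(H_{\omega,a})^2\,da$. The integrand vanishes outside an interval of length $\sqrt d\,L$. So $\mathcal I\leq8\sqrt d\,L/\zeta_d$.

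Next, $\sqrt\pi\,|y|=\int_0^\infty(1-e^{-a^2|y|^2})\,a^{-2}da$. Using $\sum_p\theta_p=0$ again,
\[
\sqrt\pi\,\mathcal I=\int_0^\infty\sum_{p,p'}\theta_p\theta_{p'}e^{-a^2|p-p'|^2}\,\frac{da}{a^2}.
\]
The Gaussian kernel is positive semidefinite, so the integrand is nonnegative. Choose $a_d>0$ with $\sum_{y\in\Z^d\setminus\{0\}}e^{-a_d^2|y|^2}\leq1/2$. For $a\geq a_d$ the kernel matrix has unit diagonal and off-diagonal row sums at most $1/2$. Its quadratic form is then at least $|\theta|^2/2$. Hence $\sqrt\pi\,\mathcal I\geq|\theta|^2/(2a_d)$, and so $|\theta|^2=O_d(L)$.
\end{proof}

\section{Proofs from Section \ref{arb}}

\subsection{Proof of Lemma \ref{regular}}\label{appregular}

For a nonempty set $R$ of rows, join $x,y\in R$ if $a_j(x)=a_j(y)$ for some $j\in S$. Call the connected components the \emph{$S$-components} of $R$, and let $B_S(R)$ be the size of the largest.

Choose $R_0$ maximizing $|R|/\prod_SB_S(R)^\beta$, and set $B_S=B_S(R_0)$. Comparison with $[m]$ gives $|R_0|\geq m^{1-2^q\beta}$. Components only shrink when rows are removed. So for every nonempty $R\subseteq R_0$ and every $U$,
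\begin{equation}\label{extremal}
|R|\leq\big(B_U(R)/B_U\big)^\beta|R_0|.
\end{equation}
We obtain $\Omega$ from $R_0$ by two rounds of deletions. Throughout, the $S$-clusters are the nonempty intersections of the current set with the $S$-components of $R_0$. This gives property 1 and the size bound on clusters.

\paragraph{First round.}
Let $U=S\cup T$. For a family $\mathcal X$ of $S$-clusters and a family $\mathcal Y$ of $T$-clusters, put $v=|\mathcal X|B_S+|\mathcal Y|B_T$ and $Z=(\bigcup\mathcal X)\cap(\bigcup\mathcal Y)$. Clearly $|Z|\leq v$. We want to enforce
\begin{equation}\label{sse}
|Z|\leq\Gamma v\,(v/B_U)^\beta
\end{equation}
for all $S,T,\mathcal X,\mathcal Y$. While there is a violation, record its set $Z$ and delete all rows of $\bigcup\mathcal X$ and $\bigcup\mathcal Y$.

A violation has $1\leq v<B_U$. So $2^{-i-1}B_U<v\leq2^{-i}B_U$ for an integer $0\leq i\leq\log_2m$. It deletes at most $v\leq2^{(i+1)\beta}|Z|/\Gamma$ rows.

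Fix $S,T,i$ and consider the sets $Z$ recorded with these values. They are disjoint. Rows from two different ones never agree in an $a_j$ with $j\in U$, since the later row would have been deleted together with the earlier set. So the $U$-components of their union have size at most $2^{-i}B_U$. By \eqref{extremal}, the union has at most $2^{-i\beta}|R_0|$ rows.

These violations therefore delete at most $2|R_0|/\Gamma$ rows. Summing over $S,T,i$, the first round deletes at most $|R_0|/4$ rows. Inequality \eqref{sse} survives further deletions.

\paragraph{Second round.}
While some $\{j\}$-cluster has fewer than $(4q)^{-1/\beta}B_{\{j\}}$ rows, delete it. For fixed $j$, the deleted clusters have distinct values of $a_j$. By \eqref{extremal} they contain at most $|R_0|/(4q)$ rows in total. So $|\Omega|\geq|R_0|/2$. Property 2 holds because $(4q)^{1/\beta}\leq K_0$.

\paragraph{Mixing.}
Let $g_1=E_S\delta_x$, $g_2=E_Tg_1$, $g_3=E_Sg_2$, and so on. Regard $g_i$ as a nonnegative function on $S$-clusters for odd $i$, and on $T$-clusters for even $i$. Give each $S$-cluster mass $B_S$ and each $T$-cluster mass $B_T$. Let $N_i=\int g_i^2$ with respect to these masses. The definitions give
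\[
\int g_i\leq1,\qquad\sum_{y\in\Omega}g_i(y)^2\leq N_i,\qquad N_{i+1}=\sum_{y\in\Omega}g_i(y)g_{i+1}(y).
\]
In particular $N_{i+1}\leq N_i$, by Cauchy--Schwarz. Put $M_i=B_UN_i$. We claim that
\begin{equation}\label{nash}
M_{i+1}\leq\sqrt{20\Gamma}\,M_i^{1-\beta/4}.
\end{equation}
This is clear if $M_i\leq1$, so suppose $M_i>1$.

For $h>0$ let $v(h)$ be the mass of $\{g_i>h\}$ plus the mass of $\{g_{i+1}>h\}$. Then $v(h)\leq2/h$ and $\int_0^\infty2h\,v(h)\,dh\leq2N_i$. Let $Z(h)$ be the set of rows where both functions exceed $h$, and put $h_0=2N_iM_i^{-1/2}$.

For $h<h_0$ we use $|Z(h)|\leq2/h$. For $h\geq h_0$ we have $v(h)/B_U\leq M_i^{-1/2}$, so \eqref{sse} gives $|Z(h)|\leq\Gamma M_i^{-\beta/2}v(h)$. Hence
\[
\sum_y\min(g_i(y),g_{i+1}(y))^2=\int_0^\infty2h|Z(h)|\,dh\leq4h_0+2\Gamma N_iM_i^{-\beta/2}\leq10\Gamma N_iM_i^{-\beta/2}.
\]
Also $\sum_y\max(g_i(y),g_{i+1}(y))^2\leq2N_i$. Writing $g_ig_{i+1}$ as the minimum times the maximum and applying Cauchy--Schwarz proves \eqref{nash}.

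Since $M_1=B_U/B_S\leq m$, iterating \eqref{nash} gives
\[
\ln M_{2\rho+1}\leq(1-\beta/4)^{2\rho}\ln m+(2/\beta)\ln(20\Gamma)\leq\ln K_0.
\]
As $|g_{2\rho+1}|^2\leq N_{2\rho+1}$, this is property 3.\qed

\subsection{Proof of Lemma \ref{flat}}\label{appflat}

The operator $F$ has at most $|Y|B_S$ nonzero blocks. So $\operatorname{tr}(F^*F)\leq(q+1)K^2|Y|/B_S$. Dividing by $\eta^2$ proves part 1.

For part 2, let $U=S\cup T$ and take a singular value decomposition $X=FF'=\sum_l\sigma_lf_l(f_l')^*$. Let $X'$ be the sum of the terms with $\sigma_l>\eta$. It is a contraction within $\eta$ of $X$. It equals $X$ times a function of $X^*X$, so it is supported on $Y$ and block diagonal over the $U$-clusters.

Entrywise, $E_S^2\leq E_S$ and $E_T^2\leq E_T$. So the block norms of $(XX^*)^\rho$ are at most the corresponding entries of $K^{4\rho}(E_SE_T)^\rho E_S$. If $g$ is a unit vector supported on one row, Lemma \ref{regular}(3) gives
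\[
\sum_{\sigma_l>\eta}\ip{f_l}{g}^2\leq\eta^{-4\rho}|(XX^*)^\rho g|^2\leq\eta^{-4\rho}K^{8\rho}K_0/B_U\leq K^{13\rho}/B_U.
\]
The same bound holds for the $f_l'$, using $X^*X$ and exchanging $S$ and $T$. By Cauchy--Schwarz, every block of $X'$ has norm at most $K^{13\rho}/B_U$.\qed

\subsection{Proof of Lemma \ref{scaling}}\label{appscaling}

Write $\lambda_u$ for the load in the system $(\Omega,u)$. For an integer $R\geq1$ let $\Sigma_R=\{u\geq0:\sum_xu_x\leq R\}$. Send $u\in\Sigma_R$ to the point of $\Sigma_R$ nearest to $(u_x+\lambda_u(x)-K_1)_x$. This map is continuous, so Brouwer's theorem gives a fixed point $u=u^R$. By the nearest point property, $u$ maximizes the linear function
\[
u'\longmapsto\sum_x(\lambda_u(x)-K_1)\,u'_x\qquad\text{on }\Sigma_R.
\]

Suppose that $\max_x\lambda_u(x)\leq K_1$ for some $R$. Then $u_x=0$ wherever $\lambda_u(x)<K_1$. By Lemma \ref{half} this covers at least half of $\Omega$, and we are done.

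Otherwise, for every $R$ the maximal load $K^{(R)}$ exceeds $K_1$. Then $\sum_xu^R_x=R$, and every row with $u_x^R>0$ has load exactly $K^{(R)}$. Pass to a subsequence on which each $u_x^R$ converges in $[0,\infty]$. The set $Y=\{x:u_x^R\to\infty\}$ is nonempty.

Consider the columns whose clusters are not contained in $Y$. They converge to vectors that vanish on $Y$. The limits are linearly independent: each is nonzero at some row $x\notin Y$, and the columns meeting $x$ have independent entries there. So the projection onto the span of those with $j\in S$ converges to a projection $P_S^\infty$ supported on $\Omega\setminus Y$. The remaining columns are supported on $Y$, so the two spans become orthogonal in the limit. Therefore
\[
\|P_S(\Omega,u^R)-P_S(Y,u^R)-P_S^\infty\|\longrightarrow0.
\]

Each $D_T$ is a polynomial without constant term in the $P_S$. Products of operators with disjoint supports vanish. So
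\[
\|D_T(\Omega,u^R)-D_T(Y,u^R)-D_T^\infty\|\longrightarrow0
\]
for a contraction $D_T^\infty$ supported on $\Omega\setminus Y$. Adding $D_T^\infty$ to $D_T(Y,u^R)$ does not change $\ell_T$ on $Y$. By uniform continuity, every $x\in Y$ has load $K^{(R)}+o(1)$ in the system $(Y,u^R)$.

Take $R$ large and $K=K^{(R)}+1$. Then every row of $Y$ has load between $K/2$ and $K$ in that system. This contradicts Lemma \ref{half}.\qed

\end{document}
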